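\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\D{\mathscr{D}}
\def\EE{\mathscr{E}}
\def\F{\mathscr{F}}
\def\XX{\mathscr{X}}
\def\hs{\mathscr{Q}}
\def\Vc{\mathcal{V}}
\def\Oc{\mathcal{O}}
\def\pp{\mathfrak{p}}
\def\loc{\mathrm{Loc}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}

\title[Normal $G$-varieties of arbitrary complexity]{On the classification of normal $G$-varieties\\ of arbitrary complexity}
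\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field. We show that the normal $G$-varieties in any equivariant birational class correspond bijectively to equivalence classes of colored divisorial fans. This removes from a theorem of Langlois the assumption that the orbits are spherical, the assumption that the characteristic is zero, and the auxiliary Galois covering. The main new ingredient is a description of the set of all $G$-invariant valuations by finitely many inequalities.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The ground field $k$ is algebraically closed, of arbitrary characteristic.

\medskip
{\bf Goal.} Let $G$ be a connected reductive group. In characteristic $0$, Langlois \cite{Lan} described the normal $G$-varieties with spherical orbits by colored divisorial fans. Our aim is to obtain such a description for \emph{every} normal $G$-variety, and to read off from it when two varieties coincide and which dominant rational maps are morphisms.

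\medskip
{\bf Context.} Fix a Borel subgroup $B\subseteq G$ and a $G$-variety $\XX$ with function field $K$. The \emph{complexity} of $\XX$ is the transcendence degree of $K^B$. A \emph{$G$-model} of $\XX$ is a normal $G$-variety whose function field is equivariantly identified with $K$. The theory of Luna and Vust \cite{LV83,Kno93,Tim97} describes the $G$-models by sets of invariant valuations and colors. These sets are infinite in general, and they are subject to the condition that a certain algebra be finitely generated \cite[Theorem 13.8]{Tim11}.

This description has been turned into convex geometry in four cases:
\begin{itemize}
\item complexity zero, by colored fans \cite{LV83,Kno91}, with a recent extension to non-reductive groups by Pezzini \cite{Pez26};
\item complexity one, by Timashev \cite{Tim97};
\item torus actions, by Altmann, Hausen and S\"uss \cite{AH06,AHS08} in characteristic $0$, and by Mart\'inez-N\'u\~nez \cite{Mar25a,Mar25b} over any field;
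\item actions with spherical orbits in characteristic $0$, by Langlois \cite[Theorems B and C]{Lan}.
\end{itemize}
We know of no comparable result for general actions of complexity at least two.

Langlois uses a theorem of Alexeev and Brion \cite[Theorem 3.1]{AB05} to pass to a Galois covering birational to a product $S\times G/H$. On this product the invariant valuations and the colors are known. No such covering exists for a general action, and in positive characteristic it may be missing even when the orbits are spherical (Example \ref{e-char2}). The basic general result on invariant valuations is due to Knop \cite{Kno93}: those which restrict to a \emph{given} geometric valuation $s$ of $K^B$ form a polyhedron. For a classification by finite data, one has to know how this polyhedron varies with $s$.

\medskip
{\bf Main results.} Put $E=K^B$. Let $K^{(B)}$ be the group of rational $B$-eigenfunctions, $M$ the lattice of their weights, and $N_\QQ=\mathrm{Hom}(M,\QQ)$. Choose a homomorphism $m\mapsto\chi^m$ from $M$ to $K^{(B)}$ such that $\chi^m$ has weight $m$. The \emph{hyperspace} $\hs$ is the set of pairs $u=(s,a)$, where $s$ is a geometric valuation of $E$ (possibly trivial) and $a\in N_\QQ$. We view $u$ as the homomorphism
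$$K^{(B)}\to\QQ,\qquad f\chi^m\mapsto s(f)+\langle m,a\rangle .$$
Restriction to $K^{(B)}$ identifies the $G$-invariant geometric valuations of $K$ with a subset $\Vc\subseteq\hs$.

For a simple root $\alpha$ with minimal parabolic subgroup $P_\alpha$, put $E_\alpha=K^{P_\alpha}$. Let $\Delta_\star$ be the set of simple roots such that $E_\alpha\neq E$. For $\alpha\in\Delta_\star$, choose any $f_\alpha\in E\setminus E_\alpha$ and set
$$r_\alpha(s)=\max\{\bar s(f_\alpha-c)\mid c\in\overline{E_\alpha}\},$$
where $\bar s$ extends $s$ to an algebraic closure of $E$. In Berkovich's language, $r_\alpha(s)$ is minus the logarithm of the radius of the point defined by $s$ on the affine line over $E_\alpha$.

\begin{thmA}
Let $\XX$ be any $G$-variety.
\begin{itemize}
\item[(i)] There exist a finite set $\Theta_0\subseteq K^{(B)}$ and, for each $\alpha\in\Delta_\star$, a non-empty finite set $\Theta_\alpha\subseteq K^{(B)}$ and an integer $n_\alpha\geq1$, such that $u=(s,a)\in\hs$ belongs to $\Vc$ if and only if
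\begin{equation}\label{eq-main}
u(\theta)\geq0\quad(\theta\in\Theta_0),\qquad
u(\theta)\geq n_\alpha r_\alpha(s)\quad(\alpha\in\Delta_\star,\ \theta\in\Theta_\alpha).
\end{equation}
\item[(ii)] There is a smooth model $\Gamma^\circ$ of $E$ such that, with finitely many exceptions, the colors correspond bijectively to the prime divisors $Y\subseteq\Gamma^\circ$ whose valuation $v_Y$ is trivial on some $E_\alpha$. The color attached to $Y$ has image $(v_Y,0)$ in $\hs$.
\item[(iii)] The set $\Vc$ is the hypercone of a semi-ample polyhedral divisor if and only if the general $G$-orbits of $\XX$ are spherical.
\end{itemize}
\end{thmA}

Thus the birational invariants which enter the Luna--Vust theory always have a finite description. By (iii), the terms $r_\alpha$ can be dispensed with exactly when the general orbits are spherical.

A \emph{colored polyhedral divisor} consists of a proper polyhedral divisor $\D$ on a model of $E$ and a set $\F$ of colors, such that each extremal vertex or ray of $\D$ comes from $\Vc$ or from $\F$ (Definition \ref{d-cpd}).

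\begin{thmB}
For any $G$-variety $\XX$, the $B$-charts of the $G$-models of $\XX$ correspond bijectively to the equivalence classes of colored polyhedral divisors.
\end{thmB}

A \emph{colored divisorial fan} is a finite set of colored polyhedral divisors whose colored faces agree along $\Vc$ (Definition \ref{d-fan}).

\begin{thmC}
For any $G$-variety $\XX$, the $G$-models of $\XX$ correspond bijectively to the equivalence classes of colored divisorial fans. The irreducible closed $G$-stable subvarieties correspond to the colored faces. A dominant equivariant rational map is a morphism if and only if it sends colored faces into colored faces. A model is complete if and only if its fan covers $\Vc$.
\end{thmC}

The precise statements are Theorems \ref{t-chart} and \ref{t-class}. The fan axiom has a finite form (Proposition \ref{p-finite}). Since the complexity is unrestricted, we also obtain the models of any variety under any connected linear algebraic group (Corollary \ref{c-nonred}). We do not classify the equivariant birational classes themselves; in this generality that problem contains the classification of all subgroups of $G$.

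Theorem A is the main novelty. Its proof uses a form of Knop's local structure theorem \cite{Kno93}, for which we include an argument. The proofs of Theorems B and C combine Knop's projective construction \cite[Theorem 3.1]{Kno91}, Timashev's treatment of charts \cite[\S\S13--14]{Tim11}, and the idea of \cite{Lan} of applying \cite{AH06} to the algebra of $U$-invariants. We give them in full because of the characteristic.

\medskip
{\bf Content of the article.} Section \ref{s-prel} gathers the tools. Parts (i) and (ii) of Theorem A are proved in Section \ref{s-val}. Part (iii) and Theorem B are proved in Section \ref{s-comb}. Section \ref{s-class} contains Theorem C and examples.

\medskip
{\bf Notation.} Varieties are integral and separated, and subgroups are closed and reduced. We write $B=TU$, with $T$ a maximal torus and $U$ the unipotent radical, and $P_u$ for the unipotent radical of a parabolic subgroup $P$. The span of the translates of $W$ under a set $H\subseteq G$ is $\langle HW\rangle$. An \emph{eigenfunction} is an element of $K^{(B)}$. We let $L\subseteq K$ be the fraction field of $E[M]=\bigoplus_m E\chi^m$. For $\Phi\subseteq K^{(B)}$, we let $\Phi^\vee$ be the set of $u\in\hs$ which are non-negative on $\Phi$.

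\section{Preliminaries}\label{s-prel}

We first state the classical results that we need, and then derive some lemmata from them.

\subsection{Valuations and colors}
Unless it is called \emph{real}, a valuation of a function field over $k$ is \emph{geometric}. This means that it is trivial, or a positive rational multiple of the order $v_D$ along a prime divisor $D$ of a normal model. By Zariski's criterion, a non-trivial $\QQ$-valued valuation over $k$ is geometric if and only if passing to its residue field lowers the transcendence degree by exactly one. Valuations remain geometric under restriction to a subfield, under extension to a finite overfield, and under the Gauss extension $w(\sum c_it^i)=\min_i(w(c_i)+i\varepsilon)$ with $\varepsilon\in\QQ$; see \cite[Appendix B]{Tim11}. In particular, each $u\in\hs$ has a \emph{monomial extension} to $L$.

A valuation $w$ of $K$ restricts to an element $\varrho(w)\in\hs$, and we put $\varrho(D)=\varrho(v_D)$. The map $\varrho$ is injective on $G$-invariant valuations (\cite{Kno93}, or Lemma \ref{l-approx} below). We call them \emph{$G$-valuations} and identify them with the elements of $\Vc$.

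The local rings of all $G$-models, viewed inside $K$, are the points of a scheme $\mathrm{Mod}_G(\XX)$. The $G$-models are its non-empty separated $G$-stable open subschemes of finite type. Any two of them share a dense $G$-stable open subset, so they have the same prime divisors apart from the $G$-stable ones. A \emph{color} is a prime divisor which is $B$-stable but not $G$-stable. We write $\mathscr P$ for the set of prime divisors which are not $B$-stable. A \emph{$B$-chart} is a non-empty $B$-stable affine open subset of a $G$-model. A \emph{$G$-cycle} is an irreducible closed $G$-stable subvariety.

The following facts hold in every characteristic.
\begin{itemize}
\item[(F1)] Let $R$ be a finitely generated commutative rational $G$-algebra and $I$ a $G$-stable ideal. Then $R^U$ is finitely generated, and each element of $(R/I)^U$ has a power which lifts to $R^U$. See \cite{Gro97} and \cite[Theorem 1.1]{Kno91}.
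\item[(F2)] On a normal $G$-variety, each line bundle has a $G$-linearizable positive power, and each orbit meets a $B$-chart. See \cite{Sum74} and \cite[Theorem 1.3]{Kno91}.
\item[(F3)] Each $G$-cycle is the center of a $G$-valuation. A finite union of $G$-models is separated if and only if each $G$-valuation has at most one center on it. A dominant $G$-morphism $X\to X'$ of normal varieties is proper if and only if each $G$-valuation of $k(X)$ whose restriction has a center on $X'$ has a center on $X$. See \cite[\S12]{Tim11}; these statements follow from normalized blow-ups and Sumihiro's equivariant completion \cite{Sum74}.
\item[(F4)] If $X_0$ is a $B$-chart, each non-zero $B$-stable ideal of $k[X_0]$ contains an eigenfunction, by the Lie--Kolchin theorem. Hence each eigenfunction is a quotient of two eigenfunctions regular on $X_0$. Also, each dense $B$-stable open subset of $X_0$ contains a chart $(X_0)_h=\{h\neq0\}$, with $h$ an eigenfunction.
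\end{itemize}

\subsection{Sections and eigenfunctions}
Given a $G$-linearized line bundle $\mathscr L$ on a $G$-model $X$, we put $R_d=H^0(X,\mathscr L^{d})$. Let $W,W'$ be non-zero finite dimensional spaces of rational sections of $\mathscr L^d$, and let $w$ be a valuation of $K$. We set
$$w(W/W')=\min_{\tau\in W}w(\tau/\xi)-\min_{\tau\in W'}w(\tau/\xi),$$
where $\xi$ is any non-zero rational section. In this notation, a single section stands for the line it spans. If $v$ is invariant under a subgroup $H$, then
\begin{equation}\label{eq-inv}
v(g\tau/\tau)=0\qquad(g\in H,\ 0\neq\tau\in R_d).
\end{equation}
Indeed, the left side is a homomorphism $H\to\QQ$, and its image is finite because $\langle H\tau\rangle$ has finite dimension.

\begin{lemma}\label{l-bundle}
Let $X_0$ be a $B$-chart and $X=G\cdot X_0$. Then $X\setminus X_0$ is a finite union of colors. Each divisor $\delta$ supported on it has a positive multiple which is the divisor of a rational $B$-eigensection of a $G$-linearized line bundle on $X$. The algebra $k[X_0]^U$ is finitely generated.
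\end{lemma}
\begin{proof}
The complement has pure codimension one since $X_0$ is affine, and it contains no orbit. By (F2) on the smooth locus, some multiple $n\delta$ is linearly equivalent to all its translates. It is Cartier on $X_0$, hence on $X$, and we may assume that $\Oc(n\delta)$ is linearized. Let $\zeta$ be its canonical section. The unit $(b,x)\mapsto(b\zeta/\zeta)(x)$ on $B\times X$ is a product of units of the two factors and equals $1$ for $b=1$. So $\zeta$ is an eigensection.

Now take $\delta$ effective with support $X\setminus X_0$. Then $k[X_0]=\bigcup_dR_d/\zeta^d$. Hence $k[X_0]$ is the degree zero part of $R'[\zeta^{-1}]$ for a finitely generated graded $G$-subalgebra $R'\subseteq\bigoplus_dR_d$ containing $\zeta$. Apply (F1) to $R'$.
\end{proof}

\begin{lemma}\label{l-generic}
Let $H\subseteq G$ be a connected subgroup and $w$ a valuation of $K$. There is an $H$-invariant valuation $w^H$ such that, for each $f\in K$, we have $w^H(f)=w(gf)$ for general $g\in H$. For $W,W'\subseteq R_d$,
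$$w^H(W/W')=w(\langle HW\rangle/\langle HW'\rangle).$$
\end{lemma}
\begin{proof}
The first assertion is Sumihiro's; see \cite[Lemma 1.4]{Kno91}. If $w=v_D$, then $w^H$ is the pull-back of $v_{H\times D}$ by the coaction, so it is geometric. Using bases, we get $w^H(W/W')=w(gW/gW')$ for general $g$. The vectors of $\langle HW\rangle$ on which $w(\cdot/\xi)$ is not minimal form a proper subspace, and it does not contain $gW$ for general $g$. The same holds for $W'$.
\end{proof}

\begin{lemma}\label{l-eigen}
Let $H\supseteq T$ be a Levi subgroup of $G$, and let $W\subseteq R_d$, with $d\geq1$, be a non-zero finite dimensional $H$-module. There exist $n\geq1$ and $(B\cap H)$-eigenvectors $\tau_1,\dots,\tau_r\in W^n$ such that $k[W]=\bigoplus_jW^j$ is finite over the subalgebra generated by the $\langle H\tau_i\rangle$. For each $H$-invariant valuation $v$ and each non-zero rational section $\xi$ of $\mathscr L^d$,
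$$n\,v(W/\xi)=\min_iv(\tau_i/\xi^n).$$
\end{lemma}
\begin{proof}
Let $I\subseteq k[W]$ be the ideal generated by the $H$-translates of all homogeneous eigenvectors of positive degree. Suppose that $k[W]/\sqrt I\neq k$. Then this reduced algebra has a homogeneous eigenvector of positive degree. By (F1), a power of it lifts to a homogeneous eigenvector of $k[W]$. This lift lies in $I$, which is absurd.

So $I$ has finite codimension. Finitely many eigenvectors suffice to generate it, and we replace them by powers $\tau_i$ of a common degree $n$. With $W'=\sum_i\langle H\tau_i\rangle$, we then have $W^{j+n}=W^jW'$ for large $j$. This gives the finiteness and the equality $n\,v(W/\xi)=v(W'/\xi^n)$. We conclude by \eqref{eq-inv}.
\end{proof}

The next lemma is a version of \cite[Lemma 19.12]{Tim11} which is uniform in the valuation.

\begin{lemma}\label{l-approx}
Let $f\in K^\times$ have no pole in $\mathscr P$. There exist $n\geq1$ and eigenfunctions $h_1,\dots,h_r$ such that
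$$n\,v(f)=\min_iv(h_i)\quad\text{and}\quad v_D(h_i)\geq n\,v_D(f)$$
for all $G$-valuations $v$, all colors $D$ and all $i$. In particular, if $f$ is regular on a $B$-chart $X_0$, so are the $h_i$. A $G$-valuation which is non-negative on $k[X_0]^U$ is non-negative on $k[X_0]$.
\end{lemma}
\begin{proof}
By (F4), some chart $X_1$ meets no $B$-stable component of the divisor of $f$. After replacing $f$ by a power, Lemma \ref{l-bundle} gives an eigensection $\zeta$ on $G\cdot X_1$ with divisor $-\sum_Dv_D(f)D$, the sum being over the colors. The section $f\zeta$ is regular. Apply Lemma \ref{l-eigen} to $W=\langle G(f\zeta)\rangle$ and put $h_i=\tau_i/\zeta^n$. By \eqref{eq-inv} we have $v(W/\zeta)=v(f)$, which gives the equality. The inequalities hold because the $\tau_i$ are regular. The last two claims follow, since the poles of an eigenfunction are $B$-stable.
\end{proof}

\begin{lemma}\label{l-ref}
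There exist a $B$-chart $X^\circ$ and a smooth affine model $\Gamma^\circ$ of $E$ with $k[X^\circ]^U=k[\Gamma^\circ][M]$, such that taking preimages gives a bijection $Y\mapsto D_Y$ from the prime divisors of $\Gamma^\circ$ to the $B$-stable prime divisors of $X^\circ$. We have $\varrho(D_Y)=(v_Y,0)$, and $D_Y$ is a color if and only if $(v_Y,0)\notin\Vc$. All this persists when $\Gamma^\circ$ is shrunk.
\end{lemma}
\begin{proof}
By Rosenlicht's theorem \cite{Ros63}, finitely many generators of $E$ are regular and separate the $B$-orbits on a dense $B$-stable open subset. Take a chart $X^\circ$ inside it on which all $\chi^m$ are units, and put $\Gamma^\circ=\Spec k[X^\circ]^B$. The extension $K/E$ is separable, as $E$ is a fixed field. After shrinking $\Gamma^\circ$, it is smooth, and $X^\circ\to\Gamma^\circ$ is a smooth surjection whose fibers are the $B$-orbits. This gives the bijection and the value of $\varrho(D_Y)$.

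If $D_Y$ is not a color, then $(v_Y,0)\in\Vc$. Conversely, a $G$-valuation with image $(v_Y,0)$ has a center on $X^\circ$ by Lemma \ref{l-approx}. This center is $B$-stable and dominates $Y$, so it is $D_Y$. Hence the closure of $D_Y$ is $G$-stable.
\end{proof}

The finitely many colors which do not meet $X^\circ$ will be called \emph{special}.

\section{Invariant valuations}\label{s-val}

To prove that an element $u\in\hs$ satisfying \eqref{eq-main} lies in $\Vc$, we lift it to a suitable valuation $w$ of $K$. We then show that replacing $w$ by $w^{P_\alpha}$ does not change its image in $\hs$.

\subsection{The radii}
The group $P_\alpha(k)$ is generated by tori, which are divisible groups. So it has no proper subgroup of finite index. In particular, $E_\alpha$ is algebraically closed in $K$. Since $\dim P_\alpha/B=1$, Rosenlicht's theorem shows that $E/E_\alpha$ has transcendence degree at most one. Hence for $\alpha\in\Delta_\star$ the element $f_\alpha$ is transcendental over $E_\alpha$, and $E/E_\alpha(f_\alpha)$ is finite.

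\begin{lemma}
The maximum defining $r_\alpha(s)$ is attained and does not depend on $\bar s$.
\end{lemma}
\begin{proof}
Write $f=f_\alpha$ and $F=\overline{E_\alpha}$. The extensions $\bar s$ are conjugate over $E$, which gives the independence. If $s$ is trivial on $E_\alpha$, then $\bar s(f-c)$ takes at most two values for $c\in F$. Otherwise $\bar s(F^\times)=\QQ$, and by Zariski's criterion the residue extension of $F(f)/F$ is transcendental. Factoring polynomials, we find $c,c'\in F$ such that $(f-c)/c'$ has value $0$ and transcendental residue. This $c$ realizes the maximum.
\end{proof}

\subsection{The local structure}
For the rest of this section, we take the line bundle from the second paragraph of the proof of Lemma \ref{l-bundle}, for some chart. By (F4), every eigenfunction is then a quotient of two $B$-eigenvectors in some $R_d$ with $d\geq1$. The geometric content of the next lemma is Knop's local structure theorem \cite[\S1]{Kno93}.

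\begin{lemma}\label{l-lift}
Let $\zeta\in R_d$, with $d\geq1$, be a $B$-eigenvector. Assume that the stabilizer $P$ of the line $k\zeta$ stabilizes every $B$-stable line in every $R_j$, $j\geq1$. Let $S_\zeta\subseteq K$ be the algebra generated by the functions $g\zeta/\zeta$, $g\in G$.
\begin{itemize}
\item[(i)] The algebra $S_\zeta^U$ is generated by a finite set $\Theta_0$ of eigenfunctions.
\item[(ii)] Each $u\in\Theta_0^\vee$ equals $\varrho(w)$ for a valuation $w$ of $K$ which is non-negative on $S_\zeta$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $S=S_\zeta$, $V=\langle G\zeta\rangle$ and $Z=\Proj k[V]\subseteq\PP(V^*)$. Then $Z_0=\Spec S$ is the open subset $\{\zeta\neq0\}$ of $Z$, and (i) follows from (F1). Let $e=\dim P_u$.

\emph{Step 1: $S^{P_u}=S^U$.} Let $H\supseteq T$ be the Levi subgroup of $P$, and let $W=(V^j)^{P_u}$. The homogeneous $(B\cap H)$-eigenvectors in $k[W]$ are $B$-eigenvectors, so by assumption they are fixed by $[H,H]$. By Lemma \ref{l-eigen}, the elements of $W$ are integral over the $[H,H]$-invariants of the domain $k[W]$. They therefore have finite $[H,H]$-orbits, and so are fixed. It remains to note that $U\subseteq P_u[H,H]$.

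\emph{Step 2: the non-empty fibers of $Z_0\to\Spec S^U$ are $P_u$-orbits of dimension $e$.} Consider
$$\widetilde Z=G\times^{P_u}Z_0=\{(gP_u,z)\in G/P_u\times Z\mid(g\zeta)(z)\neq0\}.$$
The map $G/P_u\to G/P\to\PP(V)$, $gP_u\mapsto[g\zeta]$, is affine, being a torsor under $H$ followed by a finite map. The complement of the incidence divisor in $\PP(V)\times\PP(V^*)$ is affine. Hence $\widetilde Z$ is affine.

The stabilizer of a point in a closed $G$-orbit of $\widetilde Z$ is reductive \cite{Ric77} and unipotent, hence finite. As each orbit closure contains a closed orbit, all orbits have dimension $\dim G$ and are closed. They are therefore separated by $k[\widetilde Z]^G=S^{P_u}$. This proves the claim.

\emph{Step 3: lifting.} The weight of $\zeta$ is the highest weight of $V$ and has multiplicity one. So a regular antidominant cocharacter of $T$ gives $S$ a non-negative grading with $S_0=k$. By Step 2, the algebra $S/S^U_+S$ has dimension $e$. Lift a homogeneous system of parameters of it to homogeneous elements $x_1,\dots,x_e\in S$. By the graded Nakayama lemma, $S$ is finite over $S^U[x_1,\dots,x_e]$.

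It follows that $x=(x_1,\dots,x_e)$ maps each $P_u$-orbit of $Z_0$ finitely, hence surjectively, to $\mathbb A^e$. So $x$ also maps a general $P_u$-orbit of $\XX$ onto $\mathbb A^e$. The elements of $L$ are $P_u$-invariant, and thus the $x_i$ are algebraically independent over $L$.

Extend $u$ monomially to $L$, then to $L(x_1,\dots,x_e)$ by the Gauss extension with $w(x_i)=0$, and then arbitrarily to a valuation $w$ of $K$. It is non-negative on $S^U[x_1,\dots,x_e]$, hence on $S$.
\end{proof}

\subsection{The inequalities}

\begin{proof}[Proof of Theorem A (i)]
\emph{Step 1: the sets $\Theta_\alpha$.} Let $\alpha\in\Delta_\star$. Write $f_\alpha=\eta_\alpha/\xi_\alpha$ with $B$-eigenvectors $\xi_\alpha,\eta_\alpha\in R_d$. Let $W_\alpha\subseteq R_{2d}$ be the span of the sections
$$(g\eta_\alpha)(g'\xi_\alpha)-(g\xi_\alpha)(g'\eta_\alpha)\qquad(g,g'\in P_\alpha).$$
It is a finite dimensional $P_\alpha$-module on which the unipotent radical of $P_\alpha$ acts trivially. It is non-zero because $f_\alpha\notin E_\alpha$. Lemma \ref{l-eigen}, for the Levi subgroup of $P_\alpha$, gives $B$-eigenvectors $\tau_{\alpha,i}\in W_\alpha^{n_\alpha}$. Put $\Theta_\alpha=\{\tau_{\alpha,i}/\xi_\alpha^{2n_\alpha}\}_i$. For every $P_\alpha$-invariant valuation $v$ we have
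\begin{equation}\label{eq-theta}
n_\alpha\,v(W_\alpha/\xi_\alpha^2)=\min_{\theta\in\Theta_\alpha}v(\theta).
\end{equation}

\emph{Step 2: the set $\Theta_0$.} Choose a non-empty finite list $\zeta_1,\dots,\zeta_q$ of homogeneous $B$-eigenvectors of positive degree which contains:
\begin{itemize}
\item all $\xi_\alpha$ and $\tau_{\alpha,i}$;
\item a numerator and a denominator of $\chi^m$, for each $m$ in a basis of $M$;
\item for each simple root $\beta$, an eigenvector whose line is not $P_\beta$-stable, if there is one.
\end{itemize}
Put $\zeta=\zeta_1\cdots\zeta_q$. The weight of an eigenvector is dominant, and its line is $P_\beta$-stable exactly when this weight is orthogonal to $\beta^\vee$. So $\zeta$ satisfies the assumption of Lemma \ref{l-lift}, which provides $\Theta_0$.

\emph{Step 3: the inequalities are necessary.} Let $v=(s,a)$ be a $G$-valuation. By \eqref{eq-inv}, it is non-negative on $S_\zeta$, hence on $\Theta_0$.

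Let $\alpha\in\Delta_\star$. Extend $v$ to a valuation $\bar v$ of $\overline K$, and choose $c\in\overline{E_\alpha}$ with $\bar v(f_\alpha-c)=r_\alpha(s)$. As $E_\alpha$ is algebraically closed in $K$, the minimal polynomial of $c$ over $E_\alpha$ is irreducible over $K$. So the action of $P_\alpha(k)$ extends to $K(c)$, fixing $c$. It permutes the finitely many extensions of $v$ to $K(c)$, and therefore fixes each of them. For $g,g'\in P_\alpha$ we obtain
$$v(gf_\alpha-g'f_\alpha)=\bar v\bigl(g(f_\alpha-c)-g'(f_\alpha-c)\bigr)\geq r_\alpha(s).$$
By \eqref{eq-inv}, this says that $v(W_\alpha/\xi_\alpha^2)\geq r_\alpha(s)$. Now apply \eqref{eq-theta}.

\emph{Step 4: translation by one minimal parabolic subgroup.} Let $u=(s,a)$ satisfy \eqref{eq-main}. Let $\mathcal W$ be the set of valuations $w$ of $K$ which are non-negative on $S_\zeta$ and satisfy $\varrho(w)=u$. It is non-empty by Lemma \ref{l-lift}. Fix $w\in\mathcal W$ and a simple root $\alpha$. We claim that $w'=w^{P_\alpha}$ belongs to $\mathcal W$.

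For general $g\in G$ we have
$$0\leq w(g\zeta/\zeta)=\sum_iw(\langle G\zeta_i\rangle/\zeta_i),$$
and each term on the right is at most $0$. So all these terms vanish. It follows that $w(\langle G\tau\rangle/\tau)=0$, and hence $w(\langle P_\alpha\tau\rangle/\tau)=0$, for every monomial $\tau$ in the $\zeta_i$. By Lemma \ref{l-generic},
\begin{equation}\label{eq-same}
w'(W/\tau)=w(W/\tau)
\end{equation}
whenever $W$ has the same degree as $\tau$ and is either $P_\alpha$-stable or spanned by another monomial.

Taking $W=\langle G\zeta\rangle$, we see that $w'$ is non-negative on $S_\zeta$. Taking monomials, we see that $w'$ and $w$ agree on all $\chi^m$. It remains to prove that they agree on $E$. This is clear if $E=E_\alpha$, so assume that $\alpha\in\Delta_\star$, and drop the index from $f_\alpha,\xi_\alpha,\eta_\alpha$. By \eqref{eq-same}, the valuations $w'$ and $w$ agree on $\Theta_\alpha$. Applying \eqref{eq-theta} to $w'$ then gives
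\begin{equation}\label{eq-disp}
w(W_\alpha/\xi^2)=w'(W_\alpha/\xi^2)=\frac1{n_\alpha}\min_{\theta\in\Theta_\alpha}u(\theta)\geq r_\alpha(s).
\end{equation}

We now join $w'|_E$ to $s$ by a path. Let $t\mapsto x(t)$ parametrize the root subgroup of $-\alpha$, and let $\mu\colon K\to K(t)$ be the coaction $h\mapsto x(t)h$. Extend $w$ to $\overline K$. For a real number $\varepsilon\geq0$, let $w_\varepsilon$ be the Gauss extension to $\overline K(t)$ with $w_\varepsilon(t)=\varepsilon$. Let $s_\varepsilon$ be the real valuation $w_\varepsilon\circ\mu$ of $E$.

For $h\in E^\times$, the function $\mu(h)$ is a quotient of two polynomials in $t$ with constant terms $h$ and $1$. So $s_\varepsilon(h)$ is continuous in $\varepsilon$, and equals $s(h)$ for large $\varepsilon$. Also $s_0(h)=w(x(t_0)h)$ for general $t_0\in k$. This number is $w'(h)$, because $h$ is $B$-invariant and $x(k)B$ is open in $P_\alpha$. It therefore suffices to show that the path $\varepsilon\mapsto s_\varepsilon$ is constant.

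We have
$$\mu(f)-f=\frac{\bigl((x(t)\eta)\,\xi-(x(t)\xi)\,\eta\bigr)/\xi^2}{(x(t)\xi)/\xi}.$$
The numerator is a polynomial in $t$ without constant term, with coefficients in $W_\alpha/\xi^2$. The denominator has constant term $1$, and its coefficients have non-negative value because $w(\langle G\xi\rangle/\xi)=0$. Let $\varepsilon>0$. By \eqref{eq-disp}, for every $c\in\overline{E_\alpha}$,
$$w_\varepsilon(\mu(f)-f)\geq r_\alpha(s)+\varepsilon>w(f-c),\quad\text{so that}\quad w_\varepsilon(\mu(f)-c)=w(f-c).$$
Since $\mu$ fixes $E_\alpha$, factoring polynomials shows that $s_\varepsilon$ and $s$ agree on $E_\alpha(f)$. But $E/E_\alpha(f)$ is finite, so the $s_\varepsilon$ with $\varepsilon>0$ lie in a finite set of valuations. By continuity the path is constant on $[0,\infty)$. This proves the claim.

\emph{Step 5: the inequalities are sufficient.} Choose simple roots with $G=P_{\alpha_1}\cdots P_{\alpha_l}B$. Starting from $w_0\in\mathcal W$, put $w_i=(w_{i-1})^{P_{\alpha_i}}$. By Step 4, we have $\varrho(w_l)=u$. For any $B$-eigenvectors $\xi,\eta\in R_d$, repeated use of Lemma \ref{l-generic} gives
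$$u(\eta/\xi)=w_l(\eta/\xi)=w_0(\langle G\eta\rangle/\langle G\xi\rangle)=(w_0)^G(\eta/\xi).$$
Thus $u$ is the image of the $G$-valuation $(w_0)^G$.
\end{proof}

\begin{proof}[Proof of Theorem A (ii)]
In Lemma \ref{l-ref}, shrink $\Gamma^\circ$ so that the $f_\alpha$ are regular and the elements of the $\Theta_\alpha$ are units on $X^\circ$. If $D_Y$ is a color, then some $P_\alpha$ moves it. So it does not occur in the divisor of a $P_\alpha$-invariant function, and $v_Y$ is trivial on $E_\alpha$.

Conversely, let $v_Y$ be trivial on $E_\alpha$. Then $\alpha\in\Delta_\star$, and $v_Y$ is non-trivial on $E_\alpha(f_\alpha)$ and non-negative on $f_\alpha$. Hence $r_\alpha(v_Y)>0$. As $(v_Y,0)$ vanishes on $\Theta_\alpha$, it does not belong to $\Vc$, and $D_Y$ is a color.
\end{proof}

\section{Combinatorics}\label{s-comb}

We place the polyhedral divisors of Altmann and Hausen in the hyperspace. We then use them to describe the $B$-charts and their local rings.

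\subsection{Polyhedral divisors and hypercones}
Let $\Gamma$ be a normal projective model of $E$. A \emph{polyhedral divisor} on $\Gamma$ consists of a dense open subset $\loc(\D)\subseteq\Gamma$, a polyhedral cone $\sigma\subseteq N_\QQ$, and a formal sum $\D=\sum_Y\D_Y\cdot Y$ over the prime divisors of $\loc(\D)$. Here the $\D_Y\subseteq N_\QQ$ are non-empty polyhedra with tail cone $\sigma$, almost all equal to $\sigma$. For $m\in\sigma^\vee$ put $\D(m)=\sum_Y\min\langle m,\D_Y\rangle\cdot Y$, and let
$$A(\D)=\bigoplus_{m\in\sigma^\vee\cap M}H^0(\loc(\D),\Oc(\D(m)))\,\chi^m\subseteq L.$$

We call $\D$ \emph{semi-ample} if $\loc(\D)$ is projective over an affine variety and all $\D(m)$ are semi-ample $\QQ$-Cartier divisors. Then $\D(m)$ defines a morphism $\varphi_m$ from $\loc(\D)$ onto the $\Proj$ of its section ring. We call $\D$ \emph{proper} if, moreover, $\sigma$ is strictly convex and $\varphi_m$ is birational for $m$ in the interior of $\sigma^\vee$.

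Let $\D$ be semi-ample, and let $s$ be a valuation of $E$ with center $y_s\in\Gamma$. If $y_s\in\loc(\D)$, we evaluate $s$ on $\QQ$-Cartier divisors through their local equations at $y_s$. The \emph{hypercone} of $\D$ is
$$C(\D)=\{(s,a)\in\hs\mid y_s\in\loc(\D)\text{ and }\langle m,a\rangle\geq s(\D(m))\text{ for all }m\in\sigma^\vee\}.$$
Its slice over $v_Y$ is $\D_Y$, and its slice over the trivial valuation is $\sigma$. It does not change when $\D$ is pulled back to a higher model. For $u=(s,a)\in C(\D)$ and $0\neq f\chi^m\in A(\D)$, we have a sum of two non-negative terms
\begin{equation}\label{eq-two}
u(f\chi^m)=s\bigl(\mathrm{div}f+\D(m)\bigr)+\bigl(\langle m,a\rangle-s(\D(m))\bigr).
\end{equation}

We will use the following remark on a finitely generated $M$-graded domain with weight cone $\lambda$.
\begin{itemize}
\item[$(*)$] If $m$ is in the relative interior of $\lambda$, each non-zero homogeneous element divides one whose degree is a positive multiple of $m$.
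\end{itemize}
Indeed, if $b$ has degree $m'$, then $dm-m'\in\lambda$ for large $d$. Some positive multiple $j(dm-m')$ is the degree of an element $b'\neq0$, and we take $b^jb'$.

The next lemma is a form of \cite[Theorems 3.1 and 3.4]{AH06}; see also \cite{Mar25a}.

\begin{lemma}\label{l-AH}
\begin{itemize}
\item[(i)] The hypercones of semi-ample polyhedral divisors are exactly the sets $\Phi^\vee$, with $\Phi\subseteq K^{(B)}$ finite. Given $\Phi$, such a divisor exists on every sufficiently high normal projective model of $E$.
\item[(ii)] If $C(\D)=\Phi^\vee$, then $A(\D)$ is the integral closure of $k[\Phi]$ in $L$. It is finitely generated, and it is spanned by the eigenfunctions which are non-negative on $C(\D)$.
\item[(iii)] A semi-ample $\D$ is proper if and only if $\Frac A(\D)=L$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\D$ be semi-ample. Subdivide $\sigma^\vee$ into simplicial cones on which $m\mapsto\D(m)$ is linear. On each ray choose $m\in M$ such that $\D(m)$ is Cartier and generated by finitely many sections $f_{m,i}$. Then $s(\D(m))=-\min_is(f_{m,i})$. Take for $\Phi$ the $f_{m,i}\chi^m$, together with generators of the coordinate ring of the affine base of $\loc(\D)$.

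Conversely, let $\Phi=\{f_i\chi^{m_i}\}_{1\leq i\leq r}$, and let $\sigma^\vee$ be the cone spanned by the $m_i$. Put $\Pi_m=\{c\in\QQ^r_{\geq0}\mid\sum c_im_i=m\}$, and write $f^c=\prod f_i^{c_i}$ for integral $c$. By linear programming duality, the slice $\Phi^\vee_s$ over $s$ is non-empty if and only if $s(f^c)\geq0$ for all $c\in\Pi_0\cap\ZZ^r$. In that case, for $m\in\sigma^\vee$,
$$\min\langle m,\Phi_s^\vee\rangle=-\min\Bigl\{\sum_ic_is(f_i)\Bigm|c\text{ a vertex of }\Pi_m\Bigr\}.$$
The normal cones of the slices are spanned by subsets of the $m_i$. So these functions of $m$ are all linear on the cones of one simplicial subdivision of $\sigma^\vee$. On each of its rays choose $m$ such that $\Pi_m$ has integral vertices. Let $\Gamma$ be any normal projective model such that:
\begin{itemize}
\item[(a)] the $f^c$, for $c$ in a finite generating set of the monoid $\Pi_0\cap\ZZ^r$, are morphisms to $\PP^1$;
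\item[(b)] for each chosen $m$, the $f^c$ with $c$ a vertex of $\Pi_m$ generate an invertible sheaf $\Oc(D_m)\subseteq E$.
\end{itemize}
Let $\loc(\D)$ be the open subset where the functions in (a) are finite, and put $\D_Y=\Phi^\vee_{v_Y}$. Then $\loc(\D)$ is projective over an affine variety, and it contains $y_s$ exactly when $\Phi_s^\vee\neq\emptyset$. For the chosen $m$, the divisor $\D(m)$ is the restriction of the base point free divisor $D_m$, and $s(\D(m))=\min\langle m,\Phi^\vee_s\rangle$. By linearity, $\D$ is semi-ample and $C(\D)=\Phi^\vee$.

(ii) The eigenfunctions of $A(\D)$ are non-negative on $C(\D)$ by \eqref{eq-two}. The converse is seen on the slices $\sigma$ and $\D_Y$. The integral closure of $k[\Phi]$ in $L$ is a finitely generated $T$-stable subalgebra of the normal ring $E[M]$, so it is spanned by eigenfunctions. An eigenfunction belongs to it if and only if it is non-negative for all valuations of $L$ which are non-negative on $\Phi$. The restrictions of these valuations to $K^{(B)}$ form $\Phi^\vee$.

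(iii) If $\D$ is proper, then $\Frac A(\D)$ contains $E$, and it contains $\chi^m$ for $m$ in a sublattice of finite index. So $L$ is algebraic over it, and the two fields are equal by (ii). Conversely, let $\Frac A(\D)=L$. Then $\sigma^\vee$ has full dimension. For $m$ in its interior, $(*)$ shows that each element of $E$ is a quotient of two sections of a multiple of $\D(m)$.
\end{proof}

\begin{proof}[Proof of Theorem A (iii)]
By Rosenlicht's theorem, the general orbits are spherical if and only if $K^B=K^G$, that is, $\Delta_\star=\emptyset$. In this case $\Vc=\Theta_0^\vee$, and Lemma \ref{l-AH} applies.

Suppose instead that $\alpha\in\Delta_\star$. The generic fiber of the rational map from $\Gamma^\circ$ to a model of $E_\alpha$ is a curve. Its closed points give infinitely many prime divisors $Y\subseteq\Gamma^\circ$ with $v_Y$ trivial on $E_\alpha$, and we saw that $(v_Y,0)\notin\Vc$ for these. But any hypercone contains all but finitely many of the $(v_Y,0)$.
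\end{proof}

\subsection{Faces}
Let $\D$ be proper, and put $C=C(\D)$ and $A=A(\D)$. For $u=(s,a)\in C$, let $\pp_u\subseteq A$ be the prime ideal spanned by the eigenfunctions on which $u$ is positive. By \eqref{eq-two} and semi-ampleness, the weight cone of $A/\pp_u$ is
$$\lambda_u=\{m\in\sigma^\vee\mid\langle m,a\rangle=s(\D(m))\}.$$

\begin{definition}
Let $u=(s,a)\in C$, and choose $m$ in the relative interior of $\lambda_u$. The \emph{face generated by $u$} is
$$C_u=\{u'=(s',a')\in C\mid m\in\lambda_{u'}\text{ and }\varphi_m(y_s)\in\overline{\{\varphi_m(y_{s'})\}}\}.$$
Following \cite{PS11}, we call $u$ \emph{extremal} in two cases:
\begin{itemize}
\item $u=(v_Y,a)$, where $a$ is a vertex of $\D_Y$ and $\varphi_m$ does not contract $Y$;
\item $u=(0,a)$, where $a$ is the primitive vector of a ray of $\sigma$ and $\varphi_m$ is generically finite.
\end{itemize}
\end{definition}

The next lemma shows in particular that the choice of $m$ is irrelevant.

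\begin{lemma}\label{l-face}
\begin{itemize}
\item[(i)] We have $C_u=\{u'\in C\mid\pp_{u'}\subseteq\pp_u\}$.
\item[(ii)] Up to positive multiples, the extremal elements are the valuations of the $T$-stable prime divisors of $\Spec A$. An eigenfunction which is non-negative on them belongs to $A$.
\item[(iii)] The set of extremal elements differs by a finite set from the set of all $(v_Y,0)$ with $Y\subseteq\Gamma^\circ$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The inclusion $\pp_{u'}\subseteq\pp_u$ means that each eigenfunction of $A\setminus\pp_u$ lies outside $\pp_{u'}$. By $(*)$ for $A/\pp_u$, it suffices to test those of the form $f\chi^{dm}$. By \eqref{eq-two}, they are given by the sections $f$ of $\D(dm)$ which do not vanish at $y_s$. Again by \eqref{eq-two}, the condition is that $m\in\lambda_{u'}$ and that none of these sections vanishes at $y_{s'}$. This is the definition of $C_u$.

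(ii) In the same way, the field of degree zero fractions of $A/\pp_u$ is the residue field of $\varphi_m(y_s)$. Hence
$$\mathrm{height}\,\pp_u=\mathrm{codim}\,\lambda_u+\bigl(\dim\Gamma-\dim\overline{\{\varphi_m(y_s)\}}\bigr).$$
So the height is one if $u$ is extremal. Conversely, assume that the height is one. If $\lambda_u$ has full dimension, then $\varphi_m$ is birational, and $y_s$ is the generic point of a non-contracted prime divisor $Y$. After rescaling, $s=v_Y$ and $a$ is a vertex of $\D_Y$. Otherwise $s$ is trivial, $\varphi_m$ is generically finite, and $\lambda_u=\sigma^\vee\cap a^\perp$ is a facet of $\sigma^\vee$. In both cases $u$ is a multiple of an extremal element.

Each homogeneous prime of height one is of the form $\pp_u$: take for $u$ its valuation. If $\pp_u$ has height one, the monomial extension of $u$ is a multiple of the valuation of $\pp_u$, as $A$ is normal. This proves the first assertion, and the second follows by normality.

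(iii) This follows from (ii), since $\Spec A$ and $\Spec k[\Gamma^\circ][M]$ are $T$-equivariantly birational.
\end{proof}

\subsection{Colored polyhedral divisors}

\begin{definition}\label{d-cpd}
A \emph{colored polyhedral divisor} is a pair $(\D,\F)$, where $\D$ is a proper polyhedral divisor and $\F$ is a set of colors, such that:
\begin{itemize}
\item[(a)] $\varrho(\F)\subseteq C(\D)\setminus\{0\}$;
\item[(b)] each extremal element lies in $\Vc$ or is a positive multiple of an element of $\varrho(\F)$.
\end{itemize}
Two such pairs are \emph{equivalent} if they have the same hypercone and the same set of colors.
\end{definition}

These are finite data. Indeed, for almost all $Y\subseteq\Gamma^\circ$, the element $(v_Y,0)$ is extremal and is not proportional to the image of a special color. If such a $D_Y$ is a color, then $D_Y\in\F$ by (b) and Lemma \ref{l-ref}. Thus \emph{$\F$ contains all but finitely many colors}. Conversely, for a set $\F$ with this property, all but finitely many instances of (a) and (b) hold automatically.

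The following statement is Theorem B.

\begin{theorem}\label{t-chart}
For each colored polyhedral divisor $(\D,\F)$, the ring
\begin{equation}\label{eq-ring}
\mathcal R=\bigcap_{D\in\mathscr P\cup\F}\Oc_{v_D}\ \cap\bigcap_{v\in C(\D)\cap\Vc}\Oc_v
\end{equation}
is the coordinate ring of a $B$-chart $X_0(\D,\F)$. We have $\mathcal R^U=A(\D)$, and $\F$ is the set of colors which meet this chart. Every $B$-chart arises from a unique equivalence class of colored polyhedral divisors.
\end{theorem}
\begin{proof}
\emph{From charts to divisors.} Let $X_0$ be a chart, $\F$ the set of colors which meet it, and $A=k[X_0]^U$. The algebra $A$ is finitely generated and spanned by eigenfunctions. So $A=k[X_0]\cap L$ is integrally closed in $L$, and $\Frac A=L$ by (F4). By Lemma \ref{l-AH}, we have $A=A(\D)$ for a proper $\D$, whose hypercone is determined by $A$.

Condition (a) follows from (F4), applied to the ideal of a color. For (b), write the Krull ring $A$ as $\bigcap_D(\Oc_{v_D}\cap L)$, where $D$ runs over the prime divisors of $X_0$. The localization of $A$ at any prime of height one is a member of this family \cite[Theorem 12.3]{Mat89}. If the prime is homogeneous, the corresponding $D$ is a zero of an eigenfunction. So $D$ is $G$-stable or belongs to $\F$. By Lemma \ref{l-face}, this gives (b).

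All divisors in $\mathscr P$ meet $X_0$, so $k[X_0]\subseteq\mathcal R$ by Lemma \ref{l-approx}. The opposite inclusion holds by normality, as every prime divisor of $X_0$ occurs in \eqref{eq-ring}.

\emph{From divisors to charts.} Let $(\D,\F)$ be given, and put $A=A(\D)$ and $C=C(\D)$. Then $A\subseteq\mathcal R$ by (a). Only finitely many colors lie outside $\F$. By (F4), we can choose a chart $X_1$ which meets none of them and satisfies $A\subseteq k[X_1]$. Put $X'=G\cdot X_1$, and let $\delta$ be the sum in $X'$ of the colors outside $\F$. Each $G$-stable prime divisor of $X'$ meets $X_1$, so its valuation lies in $C\cap\Vc$. Hence $\mathcal R\subseteq k[X'\setminus\delta]$.

We claim that $\Frac\mathcal R=K$. Let $0\neq f\in k[X_1]$, and let $n,h_1,\dots,h_r$ be given by Lemma \ref{l-approx}. Every eigenfunction is a quotient of eigenfunctions in $A$. By (a), each $D\in\F$ is therefore a zero of some eigenfunction in $A$. So there is an eigenfunction $h\in A$ such that $hh_i\in A$ for all $i$ and $hf$ has no pole in $\F$. For $v\in C\cap\Vc$ we get
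$$n\,v(hf)\geq\min_iv(hh_i)\geq0.$$
Thus $hf\in\mathcal R$, and the claim follows.

Choose a finite dimensional subspace $W_0\subseteq\mathcal R$ which contains $1$, generators of the algebra $A$, and generators of the field $K$. By Lemma \ref{l-bundle}, there is a linearized line bundle on $X'$ with an eigensection $\zeta$ whose divisor is a positive multiple of $\delta$. We take this multiple so large that the sections in $W_0\zeta$ are regular.

The space $W=\langle G(W_0\zeta)\rangle$ has no base point, since $\zeta$ does not vanish on $X_1$. It defines a birational $G$-morphism from $X'$ to the normalization $X''$ of $\Proj k[W]$. The subset $X_0=\{\zeta\neq0\}$ of $X''$ is a $B$-chart, and $k[X_0]$ is the integral closure of $k[W/\zeta]$. Its preimage in $X'$ is $X'\setminus\delta$, so the colors which meet $X_0$ are those of $\F$.

By \eqref{eq-inv} we have $W/\zeta\subseteq\mathcal R$, whence $A\subseteq k[X_0]\subseteq\mathcal R$. By (b) and Lemma \ref{l-face} (ii), every eigenfunction in $\mathcal R$ belongs to $A$. Thus $k[X_0]^U=A$, and the first part of the proof gives $k[X_0]=\mathcal R$.
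\end{proof}

\subsection{Localization}
We put $X(\D,\F)=G\cdot X_0(\D,\F)$. For $v\in C(\D)\cap\Vc$, the \emph{colored face generated by $v$} is the pair
$$(C_v,\F_v),\qquad\F_v=\F\cap\varrho^{-1}(C_v).$$

\begin{lemma}\label{l-local}
Let $X_0=X_0(\D,\F)$ and $X=X(\D,\F)$. A $G$-valuation $v$ has a center on $X$ if and only if $v\in C(\D)$. In this case, let $Z$ be the corresponding $G$-cycle.
\begin{itemize}
\item[(i)] Let $w$ be an element of $C(\D)\cap\Vc$, or the valuation of a color in $\F$. The center of $w$ contains $Z$ if and only if $\varrho(w)\in C_v$. In particular, $\F_v$ is the set of colors which contain $Z$.
\item[(ii)] We have $C_v=(\Oc_{X,Z}\cap K^{(B)})^\vee$.
\end{itemize}
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{l-approx}, since every $G$-cycle of $X$ meets $X_0$.

(i) If the center of $w$ contains $Z$, then $\pp_{\varrho(w)}\subseteq\pp_v$. If it does not, some $f\in k[X_0]$ satisfies $w(f)>0=v(f)$. Lemma \ref{l-approx} then gives an eigenfunction $b\in A(\D)$ with $w(b)>0=v(b)$. Now use Lemma \ref{l-face} (i).

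(ii) The poles in $X_0$ of an eigenfunction in $\Oc_{X,Z}$ are $B$-stable and do not contain $Z$. They can be cleared by a product of functions $b$ as above. So $\Oc_{X,Z}\cap K^{(B)}$ consists of the quotients $b'/b$ of eigenfunctions in $A(\D)$ with $v(b)=0$. An element $u\in\hs$ is non-negative on all of these exactly when $u\in C(\D)$ and $\pp_u\subseteq\pp_v$.
\end{proof}

Let $\phi\colon\XX\dashrightarrow\XX'$ be a dominant equivariant rational map, and mark with a prime the objects attached to $\XX'$. Restriction gives a map $\phi_*\colon\hs\to\hs'$ which sends $\Vc$ to $\Vc'$. The map $\phi$ is flat on a dense $G$-stable open subset. Hence a color dominates either $\XX'$ or a color of $\XX'$, and an element of $\mathscr P$ dominates either $\XX'$ or an element of $\mathscr P'$. We write $\phi_*\F$ for the set of colors of $\XX'$ dominated in this way by colors in $\F$.

\begin{proposition}\label{p-dom}
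Let $X=X(\D,\F)$ and $X'=X(\D',\F')$ be models of $\XX$ and $\XX'$. Let $v\in\Vc$ have center $Z$ on $X$, and let $v'=\phi_*v$ have center $Z'$ on $X'$. Then $\Oc_{X',Z'}\subseteq\Oc_{X,Z}$ if and only if
\begin{equation}\label{eq-dom}
\phi_*C_v\subseteq C'_{v'}\quad\text{and}\quad\phi_*\F_v\subseteq\F'_{v'}.
\end{equation}
\end{proposition}
\begin{proof}
Assume the inclusion of local rings. The first condition follows from Lemma \ref{l-local} (ii). If $D\in\F_v$ dominates a color $D'$, then $\Oc_{X',Z'}\subseteq\Oc_{v_D}\cap K'=\Oc_{v_{D'}}$. So $D'$ contains $Z'$, which is the second condition.

Conversely, assume \eqref{eq-dom}, and let $D\supseteq Z$ be a prime divisor of $X$. If $D$ is $G$-stable, then $v_D\in C_v$, so $v_D|_{K'}\in C(\D')\cap\Vc'$. Otherwise $D\in\mathscr P\cup\F_v$, and $v_D|_{K'}$ is trivial or a multiple of some $v_{D'}$ with $D'\in\mathscr P'\cup\F'$. In all cases $v_D$ is non-negative on $k[X_0(\D',\F')]$, by \eqref{eq-ring}. By normality, this ring lies in $\Oc_{X,Z}$. Its elements of value $0$ for $v'$ are units in $\Oc_{X,Z}$, which gives the inclusion.
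\end{proof}

\section{Classification}\label{s-class}

We now glue the charts, put the gluing condition in finite form, and give examples.

\subsection{Colored divisorial fans}

\begin{definition}\label{d-fan}
A \emph{colored divisorial fan} is a non-empty finite set $\EE$ of colored polyhedral divisors on one normal projective model of $E$, such that each $v\in\Vc$ generates the same colored face $(C_v,\F_v)$ in all members of $\EE$ whose hypercone contains it. Its \emph{support} is
$$|\EE|=\Vc\cap\bigcup_{(\D,\F)\in\EE}C(\D).$$
Two fans are \emph{equivalent} if they have the same support and each element of the support generates the same colored face in both.
\end{definition}

The following statement is Theorem C.

\begin{theorem}\label{t-class}
Let $\XX$ be any $G$-variety. For a colored divisorial fan $\EE$, put
$$X(\EE)=\bigcup_{(\D,\F)\in\EE}X(\D,\F)\subseteq\mathrm{Mod}_G(\XX).$$
\begin{itemize}
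\item[(i)] The map $\EE\mapsto X(\EE)$ is a bijection from the equivalence classes of colored divisorial fans to the $G$-models of $\XX$.
\item[(ii)] Sending the center of $v\in|\EE|$ to $(C_v,\F_v)$ is an inclusion reversing bijection from the $G$-cycles of $X(\EE)$ to the colored faces of $\EE$.
\item[(iii)] A dominant equivariant rational map $\phi\colon X(\EE)\dashrightarrow X(\EE')$ is a morphism if and only if, for each $v\in|\EE|$, we have $v'=\phi_*v\in|\EE'|$ and \eqref{eq-dom} holds. It is then proper if and only if $|\EE|=\Vc\cap\phi_*^{-1}|\EE'|$.
\item[(iv)] The variety $X(\EE)$ is complete if and only if $|\EE|=\Vc$. It is affine if and only if $\EE$ is equivalent to a fan $\{(\D,\F)\}$ in which $\F$ is the set of all colors.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\EE$ be any non-empty finite set of colored polyhedral divisors on one model. By Lemma \ref{l-local}, the $G$-valuations with a center on $X(\EE)$ are those in $|\EE|$. Apply Proposition \ref{p-dom} to the identity map, in both directions. It shows that the centers of $v$ on two of the open subsets $X(\D,\F)$ are the same point of $\mathrm{Mod}_G(\XX)$ exactly when the two colored faces agree. By (F3), the scheme $X(\EE)$ is therefore a $G$-model if and only if $\EE$ is a colored divisorial fan.

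By (F2), any $G$-model is covered by the translates of finitely many charts. By Theorem \ref{t-chart} and Lemma \ref{l-AH} (i), these come from colored polyhedral divisors on one model of $E$. So every $G$-model is of the form $X(\EE)$.

We prove (iii). If $\phi$ is a morphism, it sends the center of $v$ to a center of $v'$, and Proposition \ref{p-dom} gives \eqref{eq-dom}. Conversely, assume the conditions. By Proposition \ref{p-dom} and (F3), the map $\phi$ is defined at the generic point of every $G$-cycle. Its indeterminacy locus is closed and $G$-stable, hence empty. The properness criterion is a restatement of (F3).

Applying (iii) to the identity map in both directions shows that $X(\EE)=X(\EE')$ if and only if the fans are equivalent. This completes the proof of (i).

For (ii), let $v,w\in|\EE|$, and work in a member of $\EE$ whose hypercone contains $v$. By Lemma \ref{l-local}, the center of $w$ contains that of $v$ if and only if $w\in C_v$. By Lemma \ref{l-face} (i), this is equivalent to $C_w\subseteq C_v$, and it implies $\F_w\subseteq\F_v$. As each $G$-cycle is a center, (ii) follows.

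The first part of (iv) is (iii) for the map to a point. An affine $G$-model is a chart which meets all colors. Conversely, such a chart is $G$-stable by Lemma \ref{l-bundle}.
\end{proof}

As in \cite{AHS08,Lan}, the fan axiom and the completeness criterion involve infinitely many valuations. They can be put in finite form. For an eigenfunction $h$, let $h^\perp=\{u\in\hs\mid u(h)=0\}$. If $h\in A(\D)$, the chart $X_0(\D,\F)_h$ has hypercone $C(\D)\cap h^\perp$ and set of colors $\F\cap\varrho^{-1}(h^\perp)$. We denote its class by $(\D,\F)_h$.

\begin{proposition}\label{p-finite}
\begin{itemize}
\item[(i)] Two colored polyhedral divisors $(\D,\F)$ and $(\D',\F')$ on one model form a fan if and only if there are finitely many eigenfunctions $h_i\in A(\D)$ and $h_i'\in A(\D')$ such that
$$(\D,\F)_{h_i}=(\D',\F')_{h'_i}\quad\text{and}\quad\Vc\cap C(\D)\cap C(\D')\subseteq\bigcup_ih_i^\perp.$$
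\item[(ii)] For each finite set $\Phi\subseteq K^{(B)}$, the image of $\Vc$ in $\QQ^\Phi$ is a finite union of polyhedral cones.
\end{itemize}
Hence the inclusion in (i) and the equality $|\EE|=\Vc$ are inclusions between finite unions of polyhedral cones in a finite dimensional space.
\end{proposition}
\begin{proof}
(i) Let $X_0,X_0'$ be the two charts. If the condition holds, each $v\in\Vc\cap C(\D)\cap C(\D')$ has a center on a common open subset $(X_0)_{h_i}=(X'_0)_{h'_i}$. So its two colored faces agree.

Conversely, assume that the two pairs form a fan, and take such a $v$. The intersection $X_0\cap X_0'$ is affine. Its complement in $X_0$ is thus a union of $B$-stable prime divisors, none of which contains the center of $v$. By the proof of Lemma \ref{l-local}, there is an eigenfunction $b\in A(\D)$ with $v(b)=0$ and $(X_0)_b\subseteq X_0'$. Likewise there is an eigenfunction $h'\in A(\D')$ with $v(h')=0$ and $(X'_0)_{h'}\subseteq(X_0)_b$. For large $j$, the function $h=b^jh'$ lies in $A(\D)$, and $(X_0)_h=(X_0')_{h'}$. As $v$ varies, the open subsets $G\cdot(X_0)_h$ cover $G\cdot X_0\cap G\cdot X'_0$, and finitely many of them suffice.

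(ii) The map $w\mapsto w^G$ sends the valuations of $K$ onto $\Vc$. By Lemma \ref{l-generic}, there is a finite set $\Psi\subseteq K^\times$ such that $(w^G(h))_{h\in\Phi}$ is a piecewise linear function of $(w(\psi))_{\psi\in\Psi}$. When $w$ runs over the real valuations, the latter vectors fill a finite union of rational polyhedral cones \cite{BG84}.

It remains to see that each non-zero rational vector in this union comes from a geometric valuation. After a monomial change of coordinates, the vector is $(c,0,\dots,0)$ with $c>0$. Then $\psi_1$ is not a unit in the normalization of $k[\psi_1,\psi_2^{\pm1},\dots,\psi_r^{\pm1}]$. Take the order along a component of its zero set, extend it to $K$, and rescale.

For the last claim, take for $\Phi$ the $h_i$ together with finite sets which define the hypercones.
\end{proof}

\begin{corollary}\label{c-nonred}
Let $H\subseteq G=\mathrm{GL}_n$ be any connected linear algebraic group, and let $\mathscr Y$ be a normal $H$-variety. Put $\XX=G\times^H\mathscr Y$, with projection $\phi$ to $G/H$. The $H$-models of $\mathscr Y$ correspond bijectively to the classes of colored divisorial fans $\EE$ for $\XX$ such that $\phi_*C_v=\{0\}$ and $\phi_*\F_v=\emptyset$ for all $v\in|\EE|$.
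\end{corollary}
\begin{proof}
A normal $H$-variety $Y$ is covered by $H$-stable quasi-projective open subsets \cite{Sum74}, so $G\times^HY$ is a variety \cite[\S2]{Tim11}. The map $G\to G/H$ is a torsor under a smooth connected group. Hence $Y\mapsto G\times^HY$ identifies the $H$-models of $\mathscr Y$ with the $G$-models of $\XX$ on which $\phi$ is a morphism. The only colored face of $G/H$ is $(\{0\},\emptyset)$. Apply Theorem \ref{t-class} (iii).
\end{proof}

\subsection{Examples}

\begin{example}\emph{Generically free actions.}
Let $\XX=S\times G$, where $S$ is any normal variety and $G$ acts by left translations. For $\mathrm{GL}_n$, $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$, every action which is generically a torsor is birational to one of these. Let $B^-=TU^-$ be the opposite Borel subgroup. The big cell identifies $E$ with $k(S\times U^-)$ and $L$ with $k(S\times B^-)$. We take for $\chi^m$ the function $m^{-1}$ on the factor $T$, and for $f_\alpha$ the projection of $U^-$ to the root subgroup $U_{-\alpha}\simeq\mathbb G_a$. Then $E=E_\alpha(f_\alpha)$ for every simple root $\alpha$, and
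$$\Vc=\{(s,a)\in\hs\mid\langle\alpha,a\rangle\leq-r_\alpha(s)\text{ for all simple roots }\alpha\}.$$
So each slice is a translate of the antidominant chamber, and the radii give the translation. The colors are the preimages of the prime divisors of $S\times B\backslash G$ which dominate $S$.

Let us check the formula directly. A non-trivial invariant valuation comes from a stable prime divisor on an equivariant model \cite{Kno93}, and the map from a $G$-model to $G/B^-$ is defined in codimension one. Since $\XX=G\times^{B^-}(S\times B^-)$, it follows that $u\in\Vc$ if and only if the monomial extension of $u$ to $L$ is $B^-$-invariant. This extension is $T$-invariant, so it suffices to test the simple root subgroups.

An element $c\neq0$ of $U_{-\alpha}$ fixes $E_\alpha$ and the $\chi^m$, and sends $f_\alpha$ to $f_\alpha-c\chi^{-\alpha}$. For $b\in\overline{E_\alpha}$, it changes the value $\bar s(f_\alpha-b)$ into
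$$\min\{\bar s(f_\alpha-b),-\langle\alpha,a\rangle\}.$$
Thus it preserves the values of all eigenfunctions if and only if $-\langle\alpha,a\rangle\geq r_\alpha(s)$. In that case the generic translate of $u$ under $U_{-\alpha}T$ is $T$-invariant and agrees with $u$ on eigenfunctions. It is therefore equal to $u$, and $u$ is $U_{-\alpha}$-invariant.
\end{example}

\begin{example}\emph{Spherical orbits in characteristic $0$.}
In the setting of \cite{Lan}, we have $K=k(S\times\Omega)^F$, where $\Omega$ is a spherical homogeneous space and $F$ is a finite group. For a spherical root $\gamma$, let $h_\gamma\in k(\Omega)$ be an eigenfunction of weight $-\gamma$. The group $F$ multiplies $h_\gamma$ by roots of unity, so $h_\gamma^{|F|}\in K$. The $G$-valuations of $K$ are the restrictions of those of $k(S\times\Omega)$, and the latter are cut out by the $h_\gamma$ \cite[Proposition 2.2]{Lan}. We may therefore take $\Theta_0=\{h_\gamma^{|F|}\}_\gamma$. The colors are the $F$-orbits of colors of $\Omega$. Theorem \ref{t-class} then describes the varieties of \cite[Theorem C]{Lan} directly on a model of $k(S)^F$.
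\end{example}

\begin{example}\label{e-char2}\emph{An action without Galois splitting.}
In characteristic $2$, let $\mathrm{SL}_2$ act by conjugation on the space $\XX$ of matrices $\left(\begin{smallmatrix}x_1&x_2\\x_3&x_1\end{smallmatrix}\right)$, and put $z=x_1^2+x_2x_3$. Each fiber of $z$ consists of a fixed point and a spherical orbit of dimension two. We have $k[\XX]^U=k[z,x_3]$. With $\chi^\alpha=x_3$, the variety $\XX$ is given by the trivial polyhedral divisor with locus $\mathbb A^1$ and tail $\QQ_{\geq0}$, together with the unique color $\{x_3=0\}$.

Suppose that $K\otimes_EE'\simeq E'(\Omega)$ equivariantly over $E'$, for a finite Galois extension $E'$ of $E=k(z)$ and a homogeneous space $\Omega$. The ring
$$Q=E'[x_1,x_2,x_3]/(x_1^2+x_2x_3-z)$$
is regular, being \'etale over a localization of $k[\XX]$. Its spectrum has no $G$-stable curve. So $Q$ consists of the elements of $K\otimes_EE'$ whose translates span a finite dimensional $E'$-space, and hence $Q\simeq E'\otimes_kk[\Omega]$. Then $k[\Omega]$ is regular of finite type, and $Q$ is smooth over $E'$. This is false at $x_2=x_3=0$. Thus the Galois splittings of \cite{Lan} need not exist in positive characteristic.
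\end{example}

\begin{example}\emph{Intersections.}
In \cite[Section 2.5]{Lan}, a colored divisorial fan is required to be stable under coefficientwise intersection. This requirement cannot be kept, even in complexity zero. Let $G=\mathrm{SL}_2\times\mathbb G_m$ act on $\PP^1\times\PP^1\times\mathbb G_m$. Then $\hs=\QQ^2$ and $\Vc=\{a_1\leq0\}$, and there are two colors $D_\pm$, both with image $(1,0)$. Let $\sigma_\pm$ be spanned by $(1,0)$ and $(-1,\pm1)$. The pairs $(\sigma_\pm,\{D_\pm\})$ form a fan, as $\sigma_+\cap\sigma_-\cap\Vc=\{0\}$. Every equivalent fan contains both pairs, because the cones have full dimension. But their intersection $(\QQ_{\geq0}(1,0),\emptyset)$ is not a colored cone.
\end{example}

\end{document}
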